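\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\G}{\mathbb G}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
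\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\begin{document}
\title{The classification of normal affine surfaces with a loxodromic automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all normal affine surfaces over an algebraically closed field that have an automorphism of dynamical degree $>1$. Besides the surfaces completable by a zigzag, the algebraic torus and the possibly singular cubic surfaces of Markov type, there is exactly one more family. Its members correspond bijectively to certain arrangements of translated subtori in $\G_m^2$, and we read their automorphism groups and dynamical degrees from the arrangement. For surfaces completable by a cycle, we also obtain the classification over every perfect field.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $K$ is an algebraically closed field of any characteristic, and $X_0$ is an irreducible normal affine surface over $K$ with minimal resolution $U$. By a \emph{completion} of $X_0$ we mean a smooth projective surface $X\supset U$ whose boundary $\Delta_X=X\setminus U$ has simple normal crossings. An automorphism $f$ of $X_0$ lifts to $U$, and its \emph{dynamical degree} is
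\[
\lambda(f)=\lim_n\big((f^n)^*H\cdot H\big)^{1/n},
\]
where $H$ is any big and nef divisor on $X$. One calls $f$ \emph{loxodromic} when $\lambda(f)>1$. The group $\Aut(X_0)$ is \emph{non-elementary} when it has loxodromic elements $f,g$ with $f^a\neq g^b$ for all nonzero integers $a,b$.

A \emph{zigzag} is a chain of smooth rational curves. A \emph{cycle} will always consist of at least three smooth rational curves; shorter cycles reduce to this case by blowing up nodes. Building on Gizatullin's work \cite{Gi}, Abboud found the following necessary condition.

\begin{thm}[{\cite{Ab23}, see \cite[Proposition 3.1]{Ab25}}]\label{thm:dichotomy}
A normal affine surface with a loxodromic automorphism is completable by a zigzag or by a cycle.
\end{thm}

The main theorem of \cite{Ab25} treats the cycle case under two more hypotheses: if $X_0$ is smooth and $\Aut(X_0)$ is non-elementary, then $X_0$ is $\G_m^2$ or a cubic surface of Markov type. In characteristic zero, Chunaev, Perepechko and Shunin \cite{CPS} have since shown that the normal affine surfaces bounded by a triangle of $(-1)$-curves are the cubics of Markov type, and have computed their automorphism groups. Surfaces with a loxodromic automorphism and an elementary group are known through examples. These include spectra of cluster algebras of rank two (Blanc and Dolgachev \cite{BD}), complements of nodal anticanonical curves in del Pezzo surfaces (see Koll\'ar \cite{Ko}), and cubic surfaces $xyz=g(x,y)$ (Koll\'ar and Villalobos-Paz \cite{KV}).

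We assume only that one loxodromic automorphism exists, and give the complete list of surfaces. To state it we need a construction. Let $T=\G_m^2$. A \emph{line} of $T$ is a translate of a one-dimensional subtorus. Its \emph{direction} is a primitive vector $\pm v\in\Z^2$. An \emph{arrangement} is an effective divisor $\cA=A_1+\dots+A_n$ in which the $A_i$ are lines, not necessarily distinct. Choose the signs of their directions $v_i$ so that they lie in an open half-plane, and number them so that $a_{ij}:=\det(v_i,v_j)\geq0$ for $i<j$. We set
\begin{equation}\label{eq:d}
d(\cA)=\sum_{k\geq2}\ \sum_{i_1<\dots<i_k}a_{i_1i_2}a_{i_2i_3}\cdots a_{i_{k-1}i_k}\,a_{i_1i_k}.
\end{equation}
This integer does not depend on the half-plane, because changing the half-plane permutes the directions cyclically. We call $\cA$ \emph{wild} if $d(\cA)\geq5$. For instance, six or more lines that are not all parallel form a wild arrangement.

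Take a smooth projective toric surface whose fan contains the $v_i$. For $i=1,\dots,n$ in turn, blow up the strict transform of the toric divisor $D_{v_i}$ at the point lying over $\overline{A_i}\cap D_{v_i}$. Then remove the strict transform of the toric boundary, and contract the remaining complete curves. The result is a normal affine surface $S(\cA)$. It is smooth if and only if $\cA$ is reduced, and for wild $\cA$ it does not depend on the choices (Section~\ref{sec:arr}).

\begin{bigthm}\label{thm:A}
A normal affine surface $X_0$ over $K$ has a loxodromic automorphism if and only if it belongs to one of the following four disjoint families.
\begin{enumerate}
\item The surfaces completable by a zigzag, other than $\G_m\times\A^1$.
\item The torus $\G_m^2$.
\item The cubic surfaces of Markov type
\begin{equation}\label{eq:markov}
xyz+x^2+y^2+z^2=b_1x+b_2y+b_3z+b_0,\qquad b_i\in K \text{ arbitrary}.
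\end{equation}
\item The surfaces $S(\cA)$, where $\cA$ is a wild arrangement.
\end{enumerate}
The group $\Aut(X_0)$ is non-elementary in the first three cases and virtually cyclic in the fourth.
\end{bigthm}

\begin{rmq}
In particular, the main theorem of \cite{Ab25} holds for normal surfaces. In the cycle case, the existence of a loxodromic automorphism turns out to depend only on the self-intersections of the boundary curves (Proposition~\ref{prop:trichotomy}). Since automorphisms lift to the normalisation, Theorem~\ref{thm:A} also describes the normalisation of any affine surface with a loxodromic automorphism. We do not address the isomorphism problem inside family~(1).
\end{rmq}

\subsection{Idea of the proof}
As in \cite{Ab25}, we let automorphisms act on a circle of valuations at infinity. The cone over this circle carries the integral linear structure of Gross, Hacking and Keel \cite{GHK1}, with a monodromy $M\in\SL_2(\Z)$. A loxodromic automorphism can exist only if $M=\Id$, $M=-\Id$ or $\Tr M<-2$, and these cases give families (2), (3) and (4). In the last case, turning the half-plane used to define $S(\cA)$ produces an infinite sequence of open tori in the surface. One full turn is a loxodromic automorphism. The main point is then that every isomorphism respects this sequence of tori.

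Several tools come from the theory of cluster varieties. Toric models, and the description of mutations as elementary transformations, are taken from \cite{GHK1,GHK2}. In characteristic zero, Mandel \cite{Ma} sorted the deformation types of log Calabi--Yau surfaces by their monodromy, singled out the half-plane (``acyclic'') case, and described the action of the cluster modular group on the cone. That group acts on a family of surfaces, whereas we need all the automorphisms of one given member. We prove the facts we use from these papers, in every characteristic.

\subsection{Study of the surfaces of the fourth family}
Write $\Aut(T)=T\rtimes\GL_2(\Z)$ for the automorphism group of the variety $T$, and $G(\cA)$ for the stabiliser of $\cA$ in it.

\begin{bigthm}\label{thm:B}
Let $\cA$ and $\cA'$ be wild arrangements.
\begin{enumerate}
\item $S(\cA)\simeq S(\cA')$ if and only if some element of $\Aut(T)$ sends $\cA'$ to $\cA$.
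\item The group $G(\cA)$ is finite, and there are an explicit automorphism $\Phi$ of infinite order and an exact sequence
\[
1\longrightarrow\langle\Phi\rangle\longrightarrow\Aut(S(\cA))\longrightarrow G(\cA)\longrightarrow1.
\]
\item Define $\rho>1$ by $\rho+\rho^{-1}=d(\cA)-2$. Let $\kappa\in\{1,2,3,4,6\}$ be the number of matrices of determinant $1$ in the image of $G(\cA)$ in $\GL_2(\Z)$. Then $\lambda(\Phi)=\rho^2$, and the dynamical degrees of the automorphisms of $S(\cA)$ are exactly the numbers $\rho^{2k/\kappa}$, $k\in\Z_{\geq0}$.
\end{enumerate}
\end{bigthm}

The extension in (2) is identified in Section~\ref{sec:aut}. The surfaces of \cite{BD,KV} come from arrangements $\{P(x)Q(y)=0\}$, for which $d=\deg P\cdot\deg Q$, and $\Phi$ generalises the automorphism $\sigma_g$ of \cite{KV}. For arrangements of $n$ lines, Theorem~\ref{thm:B} gives families with $n-2$ moduli.

Finally, in the cycle case the ground field need not be algebraically closed.

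\begin{bigthm}\label{thm:C}
Let $\kk$ be a perfect field with algebraic closure $K$. Let $Y_0$ be an affine surface over $\kk$ such that $(Y_0)_K$ is irreducible, normal and completable by a cycle. Then $Y_0$ has a loxodromic automorphism defined over $\kk$ if and only if it is $\kk$-isomorphic to one of the following.
\begin{enumerate}
\item A product of two torsors under the same one-dimensional torus.
\item A surface $xyz+c_1x^2+c_2y^2+c_3z^2=b_1x+b_2y+b_3z+b_0$ with $c_1c_2c_3\neq0$.
\item The natural $\kk$-form of $S(\cA)$, where $\cA$ is a Galois invariant wild arrangement in the split torus.
\end{enumerate}
The group $\Aut_\kk(Y_0)$ is non-elementary exactly in cases \textup{(1)} and \textup{(2)}.
\end{bigthm}

\section{Two lemmas on completions}

By Goodman's theorem \cite{Go}, $\Delta_X$ is connected and is the support of an effective divisor $H$ that becomes ample once the exceptional curves of $U\to X_0$ are contracted. Thus $H$ is big and nef, and these exceptional curves are the only curves orthogonal to $H$. We also use two standard facts. The space of $2$-forms $H^0(X,K_X+\Delta_X)$ is independent of the completion. On a smooth projective rational surface, a smooth rational curve of self-intersection $0$ is a full fibre of a morphism to $\P^1$ with generic fibre $\P^1$.

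\begin{lemme}\label{lem:first}
If $\Delta_X$ is a zigzag or a cycle, then $X$ is rational. For a zigzag, $h^0(K_X+\Delta_X)=0$. For a cycle, $K_X+\Delta_X\sim0$. In particular, no surface has completions of both kinds.
\end{lemme}

\begin{proof}
By adjunction $(K_X+\Delta_X)\cdot E\leq0$ for every component $E$ of $\Delta_X$, with equality for a cycle. Hence $K_X\cdot H\leq-\Delta_X\cdot H<0$, so $X$ is birationally ruled. A ruling over a curve of positive genus would contain $\Delta_X$ in a fibre, contradicting $H^2>0$. So $X$ is rational, and
\[
h^0(K_X+\Delta_X)=h^2(\OO_X(-\Delta_X))=h^1(\OO_{\Delta_X}).
\]
This number is $0$ for a zigzag and $1$ for a cycle. In the second case take $Z\in|K_X+\Delta_X|$. As $Z\cdot H=0$, the divisor $Z$ is exceptional for $U\to X_0$. The resolution is minimal, so $Z^2=Z\cdot K_X\geq0$. Negative definiteness gives $Z=0$.
\end{proof}

A completion is \emph{cyclic} if its boundary is a cycle. The nodes of the boundary are its \emph{satellite} points, and its other points are \emph{free}. The next lemma is well known; compare \cite[Lemma 8.3]{CC}.

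\begin{lemme}\label{lem:satellite}
Any two cyclic completions of $X_0$ are dominated by a third one, obtained from each of them by blowing up satellite points.
\end{lemme}

\begin{proof}
By Lemma~\ref{lem:first} there is a $2$-form $\omega$ with divisor $-\Delta_X$ on every cyclic completion $X$. Its order along the exceptional curve over a point $p$ is $1+\operatorname{mult}_p(\operatorname{div}\omega)$. So the prime divisors over $X$ along which $\omega$ has a pole are the components of $\Delta_X$ and the curves produced by successive satellite blow-ups.

Given another cyclic completion $X'$, we can therefore blow up satellite points of $X$ until all components of $\Delta_{X'}$ appear. Call the result $X''$. The map $X'\dashrightarrow X''$ contracts no curve, so its inverse is a morphism. This morphism contracts only poles of $\omega$, so it is a sequence of satellite blow-ups.
\end{proof}

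\section{The circle at infinity and its monodromy}

\subsection{Definitions}
Let $X$ be a cyclic completion with boundary $E_1+\dots+E_r$, the indices being extended periodically to $\Z$. The monomial valuations at $E_i\cap E_{i+1}$, with weights in $\R_{\geq0}^2\setminus\{0\}$, form a quadrant. These $r$ quadrants glue to a set of valuations $B$, and $\cC_\infty=B/\R_{>0}$ is the circle at infinity of \cite{Ab25}. Its rational points are the classes of divisorial valuations.

Let $\tilde B$ and $\tilde\cC_\infty$ be the universal covers. Let $e_i\in\tilde B$ be the successive lifts of the valuations $\ord_{E_i}$, and let $\tau:e_i\mapsto e_{i+r}$ be the deck transformation. Starting from a positive basis $(u_0,u_1)$ of $\Z^2$, define vectors $u_i$ by
\begin{equation}\label{eq:rec}
u_{i-1}+(E_i^2)\,u_i+u_{i+1}=0.
\end{equation}
The \emph{developing map} $\delta:\tilde B\to\R^2\setminus\{0\}$ is linear on each quadrant and sends $e_i$ to $u_i$. It is a local homeomorphism, because $\det(u_i,u_{i+1})=1$. The \emph{monodromy} is the matrix $M\in\SL_2(\Z)$ such that $\delta\circ\tau=M\circ\delta$.

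Blowing up $E_i\cap E_{i+1}$ inserts the vector $u_i+u_{i+1}$ and changes neither $B$ nor $\delta$. By Lemma~\ref{lem:satellite}, $B$ depends only on $X_0$, and so does $\delta$ up to $\GL_2(\Z)$. The matrix $M$ is well defined up to conjugacy and inversion. Moreover, an isomorphism $f:X_0\to X_0'$ induces a homeomorphism $f_*:B\to B'$, and each lift $\tilde f$ of $f_*$ has a \emph{linear part} $L\in\GL_2(\Z)$, defined by
\begin{equation}\label{eq:linear}
\delta'\circ\tilde f=L\circ\delta.
\end{equation}
If $f$ is an automorphism preserving the orientation of $\cC_\infty$, then $\tilde f$ commutes with $\tau$. In that case $L$ lies in $\SL_2(\Z)$ and commutes with $M$.

\subsection{Dynamical degrees}

\begin{prop}\label{prop:degree}
Let $f\in\Aut(X_0)$ preserve the orientation of $\cC_\infty$, and let $\tilde f$ be a lift with linear part $L$.
\begin{enumerate}
\item If $M=\pm\Id$, or if $\tilde f$ fixes a point of $\tilde\cC_\infty$, then $\lambda(f)$ is the spectral radius of $L$.
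\item If $M\neq\pm\Id$ and $|\Tr M|\leq2$, then $\lambda(f)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\nu\in B$, let $h(\nu)>0$ be the value of $\nu$ on a local equation of $H$ at its centre. The function $h$ is linear on each quadrant, and we view it as a $\tau$-invariant function on $\tilde B$. Since $(f^n)^*H$ is supported on $\Delta_X$,
\begin{equation}\label{eq:degree}
(f^n)^*H\cdot H=\sum_{i=1}^r(H\cdot E_i)\,h(\tilde f^n e_i),\qquad H\cdot E_i>0.
\end{equation}
Over a compact subset of $\tilde\cC_\infty$, the ratio $h/\|\delta\|$ lies between two positive constants.

If $M=\pm\Id$, this ratio is $\tau$-invariant, so such bounds hold everywhere. If $\tilde f$ fixes a point of $\tilde\cC_\infty$, it fixes all its $\tau$-translates, so every orbit of $\tilde f$ in $\tilde\cC_\infty$ is bounded. In both cases \eqref{eq:degree} is comparable to $\sum_i\|L^nu_i\|$, which proves (1).

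In general, as $\tilde f$ commutes with $\tau$, there are integers $k=O(n)$ such that $\tau^{-k}\tilde f^ne_i$ lies over a fixed compact set. Hence $h(\tilde f^ne_i)=O(\|M^{-k}L^nu_i\|)$. Under the hypothesis of (2), every element of $\SL_2(\R)$ that commutes with $M$ has spectral radius $1$. So this bound is polynomial in $n$.
\end{proof}

\section{Arrangements and mutations}\label{sec:arr}

Let $N=\Z^2$ be the lattice of one-parameter subgroups of $T$, and let $\Lambda$ be the dual lattice. We write $\chi^m$ for the character given by $m\in\Lambda$. For $m\in\Lambda_\R$, define $m^\circ\in N_\R$ by
\[
\langle m,w\rangle=\det(w,m^\circ)\qquad(w\in N_\R).
\]
Thus the half-plane $\{m\leq0\}\subset N_\R$ runs counterclockwise from $m^\circ$ to $-m^\circ$. We orient $\Lambda_\R$ by means of $m\mapsto m^\circ$.

\subsection{The surface attached to a chamber}
Let $\cA$ be an arrangement. Its \emph{chambers} are the connected components of $\Lambda_\R\setminus\bigcup v_i^\perp$. A chamber $\sigma$ \emph{orients} the lines of $\cA$: we choose each $v_i$ to be positive on $\sigma$. Conversely, these orientations determine $\sigma$.

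Let $V$ be a smooth projective toric surface whose fan contains the $v_i$, and let $X_\sigma\to V$ be the sequence of blow-ups described in the introduction. Let $\Delta$ be the strict transform of the toric boundary. The surface $U_\sigma=X_\sigma\setminus\Delta$ contains $T$ and does not depend on $V$.

Consider a line of $\cA$ with oriented direction $v$ and multiplicity $\ell$. In a suitable basis of characters $(t,s)$, the line is $\{s=c\}$ and $D_v$ is $\{t=0\}$. Its exceptional curves form a chain $C_1,\dots,C_\ell$, and
\begin{equation}\label{eq:Cj}
\ord_{C_j}\text{ is monomial in }(t,s-c)\text{ with weights }(j,1).
\end{equation}
The curves $C_1,\dots,C_{\ell-1}$ are $(-2)$-curves contained in $U_\sigma$, and $C_\ell\cap U_\sigma\simeq\A^1$. These chains cover $U_\sigma\setminus T$. For $m\in\sigma\cap\Lambda$, the function $\chi^m$ is regular on $U_\sigma$ and vanishes exactly on $U_\sigma\setminus T$.

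\begin{prop}\label{prop:affine}
The surface $U_\sigma$ is the minimal resolution of a normal affine surface, and $X_\sigma$ is a cyclic completion of it. This affine surface has one singular point of type $\mathsf A_{\ell-1}$ for each line of multiplicity $\ell\geq2$, and no other singular point.
\end{prop}

\begin{proof}
Take a primitive $m\in\sigma$, and refine the fan so that it contains $\pm m^\circ$. Then $\chi^m:X_\sigma\to\P^1$ is a morphism. Its fibre over $\infty$ is supported on $\Delta$, has square $0$, and meets the section $D_{m^\circ}\subset\Delta$. So the intersection matrix of $\Delta$ has a positive eigenvalue. By the Perron--Frobenius theorem, $\Delta$ is the support of an effective divisor $H$ that is positive on each of its components.

The curves orthogonal to $H$ are the complete curves of $U_\sigma$. They do not meet $T$, because the regular functions $\chi^m$, $m\in\sigma\cap\Lambda$, separate the points of $T$. So they are the curves $C_j$ with $j<\ell$. We contract these chains to rational double points \cite{Ar}. Then $H$ becomes ample by the Nakai--Moishezon criterion, and its complement is affine.
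\end{proof}

We identify the set $B$ of this surface with $N_\R\setminus\{0\}$: a vector $w$ gives the valuation $\sum c_m\chi^m\mapsto\min\{\langle m,w\rangle:c_m\neq0\}$. We orient $\cC_\infty$ counterclockwise.

\begin{prop}\label{prop:monodromy}
We have $\Tr M=2-d(\cA)$. Suppose that $m\in\overline\sigma$ is not orthogonal to all the $v_i$, and let $\xi\in\tilde\cC_\infty$ be a lift of $[m^\circ]$. Then the angle swept by $\delta$ from $\xi$ to $\tau\xi$ lies strictly between $\pi$ and $2\pi$. In particular, $M\neq\pm\Id$ if $\cA\neq0$.
\end{prop}

\begin{proof}
For $\cA=0$, the rays of the fan satisfy \eqref{eq:rec} and $M=\Id$. Assume $\cA\neq0$, and put $M_i(w)=w+\det(v_i,w)v_i$. Lowering the self-intersection of $D_{v_i}$ by one in \eqref{eq:rec} composes $\delta$ with $M_i$ on the right when the ray of $v_i$ is crossed counterclockwise.

Let $w$ turn once counterclockwise from $m^\circ$, and normalise $\delta$ to be the identity on the half-plane $\{m\leq0\}$, which is covered first. After $w$ has crossed $v_1,\dots,v_j$, we have
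\begin{equation}\label{eq:dev}
\delta(w)=M_1\cdots M_j(w)=w+\sum_{k\geq1}\ \sum_{i_1<\dots<i_k\leq j}a_{i_1i_2}\cdots a_{i_{k-1}i_k}\det(v_{i_k},w)\,v_{i_1}.
\end{equation}
In particular $M=M_1\cdots M_n$. The map $w\mapsto\det(v_{i_k},w)v_{i_1}$ has trace $0$ if $k=1$ and $-a_{i_1i_k}$ if $k\geq2$. Comparing with \eqref{eq:d} gives $\Tr M=2-d(\cA)$.

During the second half-turn, all coefficients in \eqref{eq:dev} are nonnegative, so $\langle m,\delta(w)\rangle\geq\langle m,w\rangle>0$. At the end point,
\[
\langle m,Mm^\circ\rangle\geq\sum_i\langle m,v_i\rangle^2>0.
\]
Thus $\delta$ sweeps the angle $\pi$ and then stays in the open half-plane $\{m>0\}$.
\end{proof}

\subsection{Mutations}
Assume from now on that $\cA$ has $q\geq2$ distinct directions. It then has $2q$ chambers, and the rays that separate them are called \emph{walls}.

Let $\sigma,\sigma'$ be adjacent along the wall spanned by a primitive $m$. Let $v\in m^\perp$ be the primitive vector that is positive on $\sigma$. There is a unique polynomial $P$ with $P(0)=1$ such that $P(\chi^m)$ is an equation for the part of $\cA$ with direction $\pm v$. Define the birational map $\mu=\mu_{\sigma',\sigma}$ of $T$ by
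\begin{equation}\label{eq:mutation}
\mu(p)=v\big(P(\chi^m(p))\big)^{-1}\cdot p.
\end{equation}
In coordinates $(t,s)$ as above, with $s=\chi^m$, this is $(t,s)\mapsto(t/P(s),s)$. Formula \eqref{eq:mutation} shows that $\mu_{\sigma,\sigma'}=\mu_{\sigma',\sigma}^{-1}$. It also shows that any $g\in\Aut(T)$ conjugates the mutations of $\cA$ to the corresponding mutations of $g(\cA)$.

\begin{lemme}\label{lem:mutation}
The map $\mu$ extends to an isomorphism $U_\sigma\to U_{\sigma'}$. The induced map $\mu_*$ of $N_\R\setminus\{0\}$ is the identity on $\{m\geq0\}$, and in particular it preserves the orientation.
\end{lemme}

\begin{proof}
Use the same surface $V$ for both chambers, with a fan containing all the $\pm v_i$. Then $s:V\to\P^1$ is a morphism. A line whose direction is not $\pm v$ has the same orientation $v_i$ for $\sigma$ and $\sigma'$, and $\langle m,v_i\rangle>0$. So its centre of blow-up lies over $s=0$. The other centres lie over the roots of $P$. Hence $U_\sigma$ and $U_{\sigma'}$ lie over $\A^1$, and it suffices to extend $\mu$ locally over $\A^1$ to an isomorphism $X_\sigma\to X_{\sigma'}$ that respects the boundaries.

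Over $\{P\neq0\}$, formula \eqref{eq:mutation} defines an automorphism of $V$ that preserves each toric divisor. It fixes every point over $s=0$, since $P(0)=1$. So it lifts to the blow-ups.

Near a root $c$ of multiplicity $\ell$, both surfaces are toric in the coordinates $(t,s-c)$, by \eqref{eq:Cj}. The boundary corresponds to the rays $(\pm1,0)$. The other rays are $(j,1)$, with $0\leq j\leq\ell$ for $\sigma$ and $-\ell\leq j\leq0$ for $\sigma'$. The map $t\mapsto t/(s-c)^\ell$ identifies these two fans. It differs from $\mu$ by the multiplication of $t$ by an invertible function of $s$, which is an automorphism. This proves the first claim.

If $\langle m,w\rangle\geq0$, the valuation $w$ vanishes on $P(\chi^m)$. So $\mu_*w$ and $w$ agree on characters. Both belong to $B$, hence they are equal.
\end{proof}

Thus the affine surface $S(\cA)$ of Proposition~\ref{prop:affine} does not depend on the chamber. Number the chambers counterclockwise as $\sigma_j$, $j\in\Z$, with $\sigma_{j+2q}=\sigma_j$. Put $U_j=U_{\sigma_j}$ and $U=U_0$. Define isomorphisms $\iota_j:U_j\to U$ by
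\[
\iota_0=\mathrm{id},\qquad\iota_{j+1}\circ\mu_{\sigma_{j+1},\sigma_j}=\iota_j.
\]
Since $U_{2q}=U$, we obtain an automorphism
\[
\Phi:=\iota_{2q}\in\Aut(U)=\Aut(S(\cA)),
\]
and $\iota_{j+2q}=\Phi\circ\iota_j$ for all $j$.

\subsection{Dynamics on $\cC_\infty$ in the wild case}\label{subsec:wild}
Let $\cA$ be wild, which forces $q\geq2$. The argument of $\delta$ identifies $\tilde\cC_\infty$ with an interval of $\R$. This interval is all of $\R$. Indeed, by Proposition~\ref{prop:monodromy} some segment $[\xi,\tau\xi]$ sweeps more than a half-plane, and the same is then true of all its $\tau$-translates. Now $\tau$ is a lift to $\R$ of the action of $M$ on rays, so it commutes with the translation by $\pi$. Set
\[
\gamma(\xi)=\tau(\xi)-\pi.
\]
This is a lift of the action of $-M$, whose eigenvalues are the positive irrational numbers $\rho^{\pm1}$.

One lift $\gamma_0$ of $-M$ has fixed points, and it moves every point by less than $\pi$. We have $\gamma-\gamma_0\in2\pi\Z$, and Proposition~\ref{prop:monodromy} gives a point where $0<\gamma(\xi)-\xi<\pi$. Hence $\gamma=\gamma_0$. It follows that
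\begin{equation}\label{eq:J}
\{\xi:\tau(\xi)>\xi+\pi\}=\bigsqcup_{k\in\Z}(J+k\pi),
\end{equation}
where $J$ is an open interval between two consecutive fixed points of $\gamma$. Since $\tau(J)=J+\pi$, the set \eqref{eq:J} projects onto a single open arc $I\subset\cC_\infty$, which we identify with $J$. Linear maps send half-planes to half-planes, so the condition $\tau(\xi)>\xi+\pi$ is invariant under all isomorphisms of surfaces that preserve the orientation of the circle.

Let $\Omega\simeq\R$ be the universal cover of the circle of rays of $\Lambda_\R$. It is tiled by closed intervals $\Omega_j$ lying over the $\overline{\sigma_j}$. If $\theta\in\Omega_j$ lies over the ray of $m$, put
\[
\alpha(\theta)=(\iota_j)_*[m^\circ]\in\cC_\infty.
\]
As $\langle m,m^\circ\rangle=0$, Lemma~\ref{lem:mutation} shows that the two definitions agree on each wall.

\begin{prop}\label{prop:alpha}
The map $\alpha$ is a homeomorphism from $\Omega$ onto $I$, and $\lambda(\Phi)=\rho^2$. Each nontrivial power of $\Phi$ has exactly two fixed points on $\cC_\infty$. They are irrational, one is attracting and the other is repelling.
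\end{prop}

\begin{proof}
By Proposition~\ref{prop:monodromy} applied to each $\sigma_j$, the map $\alpha$ takes its values in $I$. It is continuous and strictly increasing on each $\Omega_j$. So it is a homeomorphism onto a subinterval of $J$.

Let $\theta$ be an interior point of $\Omega_j$, lying over $m$. Then $\theta+\pi\in\Omega_{j+q}$ lies over $-m$. Every wall $m'$ between them satisfies $\langle m',m^\circ\rangle=\det(m^\circ,m'^\circ)>0$. By Lemma~\ref{lem:mutation}, the corresponding mutations all fix $m^\circ$, so
\[
(\iota_{j+q})_*[m^\circ]=\alpha(\theta).
\]
For the surface $U_{j+q}$, the counterclockwise arc from $-m^\circ$ to $m^\circ$ develops onto a half-plane. Therefore $\alpha(\theta+\pi)+\pi\in J+\pi$ and $\alpha(\theta)\in J$ have the same image in $\cC_\infty$. This means that
\begin{equation}\label{eq:half}
\alpha(\theta+\pi)=\gamma(\alpha(\theta)),
\end{equation}
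and by continuity this holds for all $\theta$. So the image of $\alpha$ is an interval invariant under $\gamma^{\pm1}$. As $\gamma$ has no fixed point in $J$, the image is $J$.

By definition $\Phi_*\alpha(\theta)=\alpha(\theta+2\pi)$. By \eqref{eq:half}, a lift of $\Phi_*$ agrees with $\gamma^2$ on $J$. Its linear part is therefore $M^2$, and it equals $\gamma^2$ on $\R$. Proposition~\ref{prop:degree}(1) gives $\lambda(\Phi)=\rho^2$. Finally, the fixed points of any nontrivial power of $\gamma$ are the points over the two irrational eigenlines of $M$. On them $\tau$ is the translation by $\pi$, so they give two points of $\cC_\infty$, one attracting and one repelling.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

\subsection{Surfaces completable by a cycle}

\begin{lemme}\label{lem:model}
Suppose that some cyclic completion $X$ of $X_0$ has a boundary component $F$ with $F^2\geq0$. Then $U\simeq U_\sigma$ for some arrangement $\cA$, possibly zero, and some chamber $\sigma$.
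\end{lemme}

\begin{proof}
After satellite blow-ups we may assume that $F^2=0$ and that $\Delta_X$ has at least four components. Let $\varpi:X\to\P^1$ be a fibration with fibre $F$ over $\infty$. The two neighbours $E_+,E_-$ of $F$ are disjoint sections. The other components form a chain $R$ contained in one fibre, say over $0$.

Let $C\not\subset\Delta_X$ be a component of a reducible fibre, and suppose that it meets $\Delta_X$. By Lemma~\ref{lem:first} and adjunction, $0>C^2=-2+\Delta_X\cdot C$. So $C$ is a $(-1)$-curve that meets $\Delta_X$ transversally at a single free point. After contracting $C$, the boundary is still an anticanonical cycle, so we can repeat the operation. Over $0$, we contract such curves meeting $R$ until the fibre is supported on $R$. In every other fibre, we contract the component meeting $E_+$ until the fibre is irreducible.

The resulting pair $(V,D)$ is toric. Indeed, contracting $(-1)$-curves of $R$ until $R$ is irreducible gives a Hirzebruch surface with two fibres and two disjoint sections. This is a toric pair, and $(V,D)$ is obtained from it by satellite blow-ups.

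Thus $X$ is obtained from $V$ by successively blowing up free points of the strict transform of $R\cup E_+$. A free point of $D_v$ lies on the closure of a unique line of direction $v$, so the centres define an arrangement of oriented lines. On $T=V\setminus D$ the function $\varpi$ is invertible, hence a scalar multiple of a character $\chi^m$. The form $m$ is positive on the rays of $R$ and vanishes on the ray of $E_+$. A small perturbation of $m$ is positive on all these rays, and it lies in the required chamber.
\end{proof}

The next statement is due to \`El'-Huti \cite{EH} and to \cite{CPS} in characteristic zero. We include a proof that works in general.

\begin{lemme}\label{lem:markov}
A normal affine surface is completable by a triangle of $(-1)$-curves if and only if it is isomorphic to a surface \eqref{eq:markov}. Every surface \eqref{eq:markov} is normal and has a non-elementary automorphism group.
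\end{lemme}

\begin{proof}
If $\Delta_X$ is such a triangle, then $-K_X\sim\Delta_X$ is nef, of square $3$, and of degree $1$ on each side. By \cite{De}, $|-K_X|$ defines a birational morphism onto a normal cubic surface that contracts exactly the curves disjoint from $\Delta_X$. So $X_0$ is given by $xyz+Q(x,y,z)=0$ with $\deg Q\leq2$. Smoothness at the three vertices means that the coefficients of $x^2,y^2,z^2$ are nonzero. A translation removes the terms in $xy,yz,zx$, and a diagonal rescaling then gives \eqref{eq:markov}.

Conversely, the projective closure of \eqref{eq:markov} is smooth along the triangle at infinity. So its singularities are isolated, and it is normal. The triangle is a hyperplane section, so its sides $E_x,E_y,E_z$ are $(-1)$-curves. We name them so that $x$ has orders $0,-1,-1$ along them, and symmetrically for $y$ and $z$. By \eqref{eq:rec}, $M=-\Id$, and $\delta$ identifies $\cC_\infty$ with $\P^1(\R)$ in such a way that the three sides become $0,1,\infty$.

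The closure of the curve $\{y=0\}$ avoids the vertices. Hence $\nu\mapsto\nu(y)$ is linear on each quadrant of $B$, and it vanishes only on the ray of $\ord_{E_y}$. The same holds for $x$ and $z$. So the involution
\[
(x,y,z)\mapsto(b_1-yz-x,y,z)
\]
fixes the points of $\cC_\infty$ given by $E_y$ and $E_z$. It moves the third one, since $\ord_{E_x}(b_1-yz-x)=-2$. By \eqref{eq:linear}, it acts as the unique nontrivial element of $\PGL_2(\Z)$ with these two fixed points.

The three involutions of this kind therefore act as $\zeta\mapsto-\zeta$, $\zeta\mapsto2-\zeta$ and $\zeta\mapsto\zeta/(2\zeta-1)$. They generate a group containing $\zeta\mapsto\zeta+2$ and $\zeta\mapsto\zeta/(2\zeta+1)$, hence the level two congruence subgroup of $\PSL_2(\Z)$. This subgroup has hyperbolic elements with different fixed points. By Proposition~\ref{prop:degree}(1), they come from loxodromic automorphisms without a common iterate.
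\end{proof}

\begin{prop}\label{prop:trichotomy}
Let $X_0$ be a normal affine surface completable by a cycle, with monodromy $M$.
\begin{enumerate}
\item $M=\Id$ if and only if $X_0\simeq\G_m^2$.
\item $M=-\Id$ if and only if $X_0$ is of Markov type.
\item $\Tr M<-2$ if and only if $X_0\simeq S(\cA)$ with $\cA$ wild.
\end{enumerate}
In all other cases $X_0$ has no loxodromic automorphism.
\end{prop}

\begin{proof}
We have already computed the monodromy of the three kinds of surfaces. It remains to show that every other surface satisfies $M\neq\pm\Id$ and $|\Tr M|\leq2$. Proposition~\ref{prop:degree}(2), applied to the square of an automorphism, then gives the last claim.

If Lemma~\ref{lem:model} applies, this follows from Proposition~\ref{prop:monodromy}, because $\cA\neq0$ and $0\leq d(\cA)\leq4$. Otherwise, take a cyclic completion with as few boundary components as possible. They all have negative self-intersection. One of them is a $(-1)$-curve, since a cycle of curves of self-intersection $\leq-2$ is negative semi-definite. By minimality the cycle is a triangle, with self-intersections $-1,-1-a,-1-b$ for some $a,b\geq0$.

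Its intersection form is the orthogonal sum of $(-1)$ and $\left(\begin{smallmatrix}-a&2\\2&-b\end{smallmatrix}\right)$. It takes a positive value on $H$, so $ab<4$. In a suitable basis, \eqref{eq:rec} gives
\[
M=\begin{pmatrix}-1&-b\\a&ab-1\end{pmatrix},\qquad-2\leq\Tr M=ab-2\leq1.
\]
This matrix is $\pm\Id$ only if $a=b=0$, and then $X_0$ is of Markov type by Lemma~\ref{lem:markov}.
\end{proof}

\subsection{Surfaces completable by a zigzag}
The group $\Aut(X_0)$ acts by isometries on the hyperbolic space $\mathbb H$ inside the Picard--Manin space of $X$. A subgroup has bounded orbits if and only if its degrees are bounded, and the translation length of $f$ is $\log\lambda(f)$; see \cite{Ca}. We use the following part of Gromov's classification (see \cite[Section 3]{CCMT}). If a group of isometries of a geodesic hyperbolic space has unbounded orbits and no finite orbit on the boundary, then it contains two loxodromic isometries with disjoint pairs of fixed points.

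\begin{prop}\label{prop:zigzag}
If $X_0$ is completable by a zigzag and $X_0\not\simeq\G_m\times\A^1$, then $\Aut(X_0)$ is non-elementary.
\end{prop}

\begin{proof}
\emph{First step: two fibrations.} This part is classical, see \cite{DG}. The zigzag is not negative semi-definite. So after contracting $(-1)$-curves and then blowing up, it contains a $0$-curve that has a neighbour. Elementary transformations at a $0$-curve change the self-intersections by $(a,0,b)\mapsto(a\mp1,0,b\pm1)$, or by $(0,b)\mapsto(0,b\pm1)$ at an end. We can thus create two adjacent $0$-curves and move them along the zigzag by $(a,0,0)\leftrightarrow(0,0,a)$. Hence we may assume that the zigzag is $F,E,C_1,\dots,C_k$, in this order, with $F^2=E^2=0$.

Let $x,y:X\to\P^1$ be fibrations with polar divisors $F$ and $E$. The morphism $(x,y):X\to\P^1\times\P^1$ is birational, because $F\cdot E=1$. The generic fibre of $x:X_0\to\A^1$ is the affine line with coordinate $y$.

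If $k=0$, put $x'=y$. If $k>0$, the curves $C_i$ lie in a fibre $\{x=c\}$ with $c\neq\infty$. Move the two $0$-curves to the other end of the zigzag. The curve $C_k$ is never contracted, and it becomes the polar divisor of a function $x'\in K[X_0]$ whose generic fibre is again an affine line.

Suppose that $K(x')=K(x)$, so that $k>0$. Then $x'$ is a M\"obius function of $x$ with a pole at $c$, and $x-c$ is invertible on $U$. It follows that $U$ is the full preimage of $(\A^1\setminus\{c\})\times\A^1$ under $(x,y)$. This gives $X_0\simeq\G_m\times\A^1$, which is excluded. So the fibrations $x$ and $x'$ are distinct. Their fibre classes $F,F'$ give two distinct points of $\partial\mathbb H$.

\emph{Second step: the action on $\mathbb H$.} Choose a nonzero $p\in K[x]$ such that a finite set of generators of $K[X_0]$ lies in $p^{-1}K[x,y]$. For $Q\in K[x]$, the map $(x,y)\mapsto(x,y+p(x)Q(x))$ changes each generator by an element of $K[x,y]\subset K[X_0]$. So does its inverse, hence it is an automorphism of $X_0$. These maps form a group that fixes $F$ and has unbounded degrees.

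This group has no finite orbit in $\partial\mathbb H\setminus\{[F]\}$. Otherwise a subgroup of finite index would fix a point $[W]\neq[F]$. It would fix the class $W$ itself, since $W\cdot F>0$. It would then fix the class $F+W$, which has positive square, and so its orbits would be bounded. The same argument applies to $F'$. Therefore $\Aut(X_0)$ has unbounded orbits and no finite orbit in $\partial\mathbb H$, and Gromov's classification concludes the proof.
\end{proof}

\subsection{End of the proof}
Every automorphism of $\G_m\times\A^1$ preserves the fibration over $\G_m$, so none is loxodromic. By Theorem~\ref{thm:dichotomy} and Proposition~\ref{prop:trichotomy}, a surface with a loxodromic automorphism therefore belongs to one of the four families. These are disjoint by Lemma~\ref{lem:first} and Proposition~\ref{prop:trichotomy}.

The automorphism group is non-elementary in family (1) by Proposition~\ref{prop:zigzag}, in family (2) because it contains $\GL_2(\Z)$, and in family (3) by Lemma~\ref{lem:markov}. In family (4), $\Phi$ is loxodromic by Proposition~\ref{prop:alpha}. That it generates a subgroup of finite index is part of Theorem~\ref{thm:B}, whose proof below does not use this section. \qed

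\section{Isomorphisms and automorphisms}\label{sec:aut}

\subsection{A characterisation of the tori $\iota_j(T)$}

\begin{lemme}\label{lem:character}
Let $\sigma$ be a chamber of an arrangement, and let $m\in\sigma$ be primitive. Let $\psi$ be a regular function on $U_\sigma$ with the same polar divisor as $\chi^m$ on every cyclic completion. If $\psi^{-1}(0)$ contains a curve isomorphic to $\A^1$, then $\psi\in K^\times\chi^m$.
\end{lemme}

\begin{proof}
On a suitable cyclic completion, $\chi^m$ is a morphism to $\P^1$ with generic fibre $\P^1$. So its polar divisor has $h^0=2$, and $\psi=a\chi^m+b$ with $a\neq0$. The fibres of $\chi^m:U_\sigma\to\A^1$ over nonzero values are isomorphic to $\G_m$. Hence $b=0$.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $\cA$ be wild, with $U$ and $\iota_j$ as above. Let $U'$ be the surface attached to a chamber $\sigma'$ of a wild arrangement $\cA'$, and let $\phi:U'\to U$ be an isomorphism. Then there is a unique pair $(g,j)\in\Aut(T)\times\Z$ such that
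\[
g(\cA')=\cA,\qquad g(\sigma')=\sigma_j,\qquad\phi=\iota_j\circ g.
\]
\end{prop}

\begin{proof}
Exchanging the two coordinates of the source torus if necessary, we may assume that $\phi_*$ preserves the orientation. By Proposition~\ref{prop:monodromy} and the definition of $I$, the set
\[
I'=\{\phi_*[m'^\circ]:m'\in\sigma'\}
\]
is an open arc contained in $I$. By Proposition~\ref{prop:alpha}, it meets the interior of some $\alpha(\Omega_j)$. So there are a primitive $m'\in\sigma'$ and an element $m\in\sigma_j$ with $\phi_*[m'^\circ]=(\iota_j)_*[m^\circ]$. This point is divisorial, so we can take $m$ primitive. Put $g=\iota_j^{-1}\circ\phi:U'\to U_j$. Then $g_*m'^\circ=m^\circ$.

We can normalise the developing maps of $U'$ and $U_j$ to be the identity on $\{m'\leq0\}$ and $\{m\leq0\}$ respectively. These half-planes start at $m'^\circ$ and $m^\circ$. By \eqref{eq:linear}, $g_*$ maps the first onto the second by an element of $\SL_2(\Z)$ that sends $m'^\circ$ to $m^\circ$. Hence $\langle m,g_*w\rangle$ is negative exactly when $\langle m',w\rangle$ is, and then the two are equal. In other words, $g^*\chi^m$ and $\chi^{m'}$ have the same polar divisor on every cyclic completion. By Lemma~\ref{lem:character} they are proportional. Their zero sets are $g^{-1}(U_j\setminus T)$ and $U'\setminus T$. So $g(T)=T$, that is, $g\in\Aut(T)$.

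The map $g$ sends the curves of $U'\setminus T$ bijectively to those of $U_j\setminus T$. By \eqref{eq:Cj}, the valuation $\nu$ of such a curve determines the oriented line it comes from: the restriction of $\nu$ to characters is a positive multiple of $v$, and $c$ is the only scalar with $\nu(s-c)>0$. A line of multiplicity $\ell$ accounts for exactly $\ell$ curves. Thus $g$ sends $\cA'$ to $\cA$ and respects the orientations, so that $g(\sigma')=\sigma_j$.

For uniqueness, let $(g,j)$ be any pair as in the statement. Then $g_*$ preserves the orientation, so $I'$ is the interior of $\alpha(\Omega_j)$. Since $\alpha$ is injective, this determines $j$, and then $g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Part (1) follows from Proposition~\ref{prop:rigid} and Lemma~\ref{lem:mutation}.

Write $G=G(\cA)$. The linear parts of its elements permute the finite spanning set $\{\pm v_i\}$. Its translations permute the finite nonempty set of points where two distinct lines of $\cA$ meet. So $G$ is finite.

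Let $\tilde G$ be the group of pairs $(g,\epsilon)$, where $g\in G$ and $\epsilon:\Z\to\Z$ is a map $j\mapsto\pm j+e$ such that $g(\sigma_j)=\sigma_{\epsilon(j)}$ for all $j$. As $2q\geq4$, each $g$ determines $\epsilon$ up to adding a multiple of $2q$. Thus $\tilde G$ is an extension of $G$ by $\Z$. Since $G$ is compatible with mutations, the automorphism
\[
\Theta(g,\epsilon)=\iota_{\epsilon(j)}\circ g\circ\iota_j^{-1}\in\Aut(U)
\]
does not depend on $j$. It follows that $\Theta$ is a homomorphism. Proposition~\ref{prop:rigid}, applied with $(\cA',\sigma')=(\cA,\sigma_0)$, says that it is bijective:
\[
\Theta:\tilde G\xrightarrow{\ \sim\ }\Aut(S(\cA)).
\]
It sends $(\mathrm{id},\,j\mapsto j+2q)$ to $\Phi$. This proves (2).

If $\epsilon(j)=-j+e$, then $(g,\epsilon)$ has finite order. If $\epsilon(j)=j+e$, then $\Theta(g,\epsilon)^{|G|}=\Phi^{e|G|/2q}$, and Proposition~\ref{prop:alpha} gives $\lambda(\Theta(g,\epsilon))=\rho^{|e|/q}$. The linear parts of determinant $1$ form a cyclic group of order $\kappa$, which acts freely on the $2q$ chambers. So the integers $e$ that occur are exactly the multiples of $2q/\kappa$. This proves (3). \qed

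\subsection{Proof of Theorem \ref{thm:C}}
Put $X_0=(Y_0)_K$ and $\Gamma=\Gal(K/\kk)$. A conjugate of a cyclic completion is a cyclic completion with the same self-intersections. So $\Gamma$ acts on $B$ by maps satisfying \eqref{eq:linear}. It acts through a finite group, since a cyclic completion and its boundary curves are defined over a finite extension of $\kk$.

Suppose that $f$ is a loxodromic automorphism defined over $\kk$. Then $f_*$ commutes with $\Gamma$, and Theorem~\ref{thm:A} leaves three cases for $X_0$.

\emph{The torus.} Here $Y_0$ is a torsor under the torus with character module $K[X_0]^\times/K^\times$. An element of finite order of $\GL_2(\Z)$ that commutes with a hyperbolic matrix is $\pm\Id$. So this torus is $T_1\times T_1$ with $\dim T_1=1$, and $Y_0=Y_1\times Y_2$ for two $T_1$-torsors $Y_i$.

Conversely, $H^1(\kk,T_1)$ is killed by $2$. So for any two such torsors there are $\kk$-morphisms $\psi_i:Y_i\to T_1$ with $\psi_i(tp)=t^2\psi_i(p)$. The automorphisms $(\psi_2(p_2)p_1,p_2)$ and $(p_1,\psi_1(p_1)p_2)$ of $Y_1\times Y_2$ have linear parts $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. They generate a non-elementary group.

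In the two other cases, $\Gamma$ acts trivially on $B$. Indeed, some power of $f$ has a unique attracting fixed point on $\cC_\infty$, and this point is irrational. For Markov type this holds because $f^2$ acts as a hyperbolic element of $\PSL_2(\Z)$. For $S(\cA)$ it follows from Theorem~\ref{thm:B} and Proposition~\ref{prop:alpha}. An element of $\Gamma$ fixes this point, and acts near it by a matrix of finite order in $\GL_2(\Z)$ that fixes an irrational ray. Such a matrix is the identity, so the element acts trivially on $B$.

\emph{Markov type.} The space $\langle1,x\rangle$ consists of the regular functions with no pole along $E_x$ and at most simple poles along $E_y$ and $E_z$. So it is $\Gamma$-invariant, as are $\langle1,y\rangle$ and $\langle1,z\rangle$. After an affine change of each variable, $x,y,z$ are defined over $\kk$. A translation over $\kk$ then gives the equation in (2). Conversely, the three involutions of such a surface are defined over $\kk$. They generate a non-elementary group by the proof of Lemma~\ref{lem:markov}.

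\emph{The surfaces $S(\cA)$.} Choose a basis $m_1,m_2$ of $\Lambda$ contained in $\sigma_0$. Since $\Gamma$ acts trivially on $B$, Lemma~\ref{lem:character} applies to every conjugate of $\chi^{m_i}$. So the line $K\chi^{m_i}$ is $\Gamma$-invariant, and by Hilbert's Theorem~90 it is spanned by a function defined over $\kk$. These two functions make $T\subset U$ a split torus over $\kk$. The group $\Gamma$ permutes the curves of $U\setminus T$, so it preserves $\cA$. Finally, $\kk[Y_0]$ is the ring of invariants of $K[S(\cA)]\subset K[T]$, which is what we mean by the natural $\kk$-form.

Conversely, if $\cA$ is Galois invariant, then the polynomials $P$ in \eqref{eq:mutation} have coefficients in $\kk$. So the loxodromic automorphism $\Phi$ is defined over $\kk$. The group $\Aut_\kk(Y_0)$ is virtually cyclic by Theorem~\ref{thm:B}. \qed

\end{document}
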